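\documentclass{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\II}{I\!I}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

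\title[Universal index bounds]{Universal index bounds for minimal hypersurfaces in non-negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed, connected, two-sided minimal hypersurface in a manifold of non-negative sectional curvature has first Betti number at most a constant times its index, apart from a totally geodesic exception. The constant depends only on the dimension. In particular, the Marques--Neves--Schoen inequality holds in every dimension, with one constant, for two-sided hypersurfaces of all manifolds with non-negative sectional and positive Ricci curvature. The hypersurface need not be embedded, and no bound on its volume or on the ambient geometry is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma^n\to M^{n+1}$, $n\geq2$, be a closed immersed minimal hypersurface with unit normal $\nu$ and shape operator $A$. Its index $\Ind(\Sigma)$ is the number of negative eigenvalues of $-\Delta-|A|^2-\Ric(\nu,\nu)$. Min-max theory produces minimal hypersurfaces with controlled index, and one would like to deduce control of their topology. The expected statement is the following (see \cite{Neves,ACS}), where $b_1$ is the first Betti number with real coefficients.

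\begin{conjecture}[Marques--Neves--Schoen]
If $M$ is closed and has positive Ricci curvature, then there is $C>0$ such that $b_1(\Sigma)\leq C\Ind(\Sigma)$ for all closed, embedded, orientable minimal hypersurfaces $\Sigma\subset M$.
\end{conjecture}

Following work of Ros \cite{Ros} on flat $3$-tori, this was proved for round spheres by Savo \cite{Savo}, and for compact rank one symmetric spaces by Ambrozio, Carlotto and Sharp \cite{ACS}. Their method needs a suitable immersion of $M$ into a Euclidean space. Gorodski, Mendes and Radeschi \cite{GMR} found such immersions for many isoparametric submanifolds and some symmetric spaces of higher rank, and showed that the resulting bounds survive small changes of the metric. For general compact symmetric spaces, Mendes and Radeschi \cite{MR} bounded $b_1$ by index plus nullity. For $n\leq 6$, Song \cite{Song} bounded all Betti numbers linearly in the index, with a constant depending on $M$ and on a bound for the volume of $\Sigma$. Recently Caniato \cite{Caniato} proved $b_1\leq16\Ind$ for orientable two-sided surfaces in every $3$-manifold with $\Ric>0$. Such a universal constant does not exist in higher dimensions: for each $n\geq3$, M\'aximo, Reiser and Semola \cite{MRS} constructed manifolds with $\Ric>0$ containing two-sided minimal hypersurfaces of index one and arbitrarily large $b_1$.

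Our main result is that a universal constant does exist, in every dimension, when the sectional curvature is non-negative.

\begin{maintheorem}\label{MT:sec}
For each $n\geq2$ there is a constant $C(n)$ with the following property. Let $M^{n+1}$ be any Riemannian manifold with $\sec\geq0$, and $\Sigma\to M$ a closed, connected, two-sided, immersed minimal hypersurface. Then
\[ b_1(\Sigma)\leq C(n)\Ind(\Sigma), \]
unless $\Sigma$ is totally geodesic with $\Ric(\nu,\nu)\equiv0$, in which case $b_1(\Sigma)\leq n$.
\end{maintheorem}

One may view this as a version for minimal hypersurfaces, in degree one, of Gromov's Betti number theorem \cite{Gromov}. It applies to all positively curved manifolds and all compact symmetric spaces. It is uniform along sequences of ambient metrics that collapse or have unbounded curvature. By \cite{MRS}, the hypothesis $\sec\geq0$ cannot be replaced with $\Ric>0$, and two-sidedness cannot be dropped either (Remark \ref{R:lens}). We do not address the Conjecture for arbitrary metrics with $\Ric>0$, where the constant must depend on $M$.

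The bound is also robust in the sense of \cite{GMR}. Throughout we fix $\theta=n/(n+1)$.

\begin{maintheorem}\label{MT:robust}
Theorem \ref{MT:sec} remains true if $\sec\geq0$ is replaced with the following condition: for every orthonormal frame $\nu,e_1,\ldots,e_n$ of $M$ and all $\sigma_1,\ldots,\sigma_n\geq0$,
\begin{equation}\label{E:cond}
\Ric(\nu,\nu)\geq0,\qquad \sum_{i<j}(\sigma_i+\sigma_j)^2\sec(e_i\wedge e_j)+\theta\Ric(\nu,\nu)\sum_i\sigma_i^2\geq0 .
\end{equation}
\end{maintheorem}

On a closed manifold, the strict form of \eqref{E:cond} is $C^2$-open. It holds when $\sec\geq0$ and $\Ric>0$, and also for the isoparametric examples of \cite{GMR} (Proposition \ref{P:iso}). Without any curvature assumption, the metric enters only through a volume term:

\begin{maintheorem}\label{MT:volume}
For every closed Riemannian manifold $M^{n+1}$ there is $C_M$ such that all closed, two-sided, immersed minimal hypersurfaces satisfy
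\[ b_1(\Sigma)\leq C(n)\Ind(\Sigma)+C_M\vol(\Sigma). \]
\end{maintheorem}

All three theorems follow from an intrinsic statement, Theorem \ref{T:main}. Its proof is by contradiction, and we do not compute $C(n)$.

Instead of immersing $M$ in a Euclidean space, we arrange the harmonic $1$-forms of $\Sigma$ into a vector-valued form $F$, and use the entries of the matrix $(FF^T)^{1/2}$ as test functions. Matrix-valued test functions go back to Bourguignon, Li and Yau \cite{BLY}, and our way of discarding the negative eigenfunctions is close to that of \cite{Caniato}. A new Bochner formula, involving sectional curvature, shows that the second variations of these functions have non-positive sum. This is sharp for surfaces, so it does not yet bound the index. It does show that, if $\Ind(\Sigma)\ll b_1(\Sigma)$, then $\nabla F$ is almost orthogonal to every field of bounded energy. From this we construct functions that are almost orthogonal to all divergences, and then show that they are nevertheless close to divergences. This last step is of div-curl type, and uses the conservation law familiar from harmonic maps into spheres \cite{Helein}.

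Section \ref{S:bochner} contains the Bochner formula. In Section \ref{S:index} we state Theorem \ref{T:main} and derive the basic estimate for closed forms. Section \ref{S:proof} is the proof of Theorem \ref{T:main}. In Section \ref{S:hyp} we deduce Theorems \ref{MT:sec}, \ref{MT:robust} and \ref{MT:volume}, and discuss examples.

\section{A Bochner formula}\label{S:bochner}

\subsection{Preliminaries}
Let $\Sigma^n$ be a closed connected Riemannian manifold. We identify $1$-forms with vector fields. Norms of matrices and tensors are Hilbert--Schmidt norms, unless marked $|\cdot|_{op}$.

A \emph{family} is an $\R^d$-valued $1$-form $F$, for some $d$. At each point it is a linear map $T_x\Sigma\to\R^d$, and we put
\[ S=(F^TF)^{1/2},\qquad \Phi=(FF^T)^{1/2},\qquad \sigma(F)=\tr S . \]
Thus $|S|=|\Phi|=|F|\leq\sigma(F)\leq\sqrt n|F|$, and $\sigma$ is a norm. We compute in an orthonormal frame $e_i$ that diagonalizes $S$ at the given point, with eigenvalues $\sigma_i$. We write $F_i=F(e_i)$, and $K_{ij}$ for the sectional curvature of $\Sigma$ at $e_i\wedge e_j$. For closed forms $\omega,\eta$, the usual Bochner formula reads
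\begin{equation}\label{E:bochner}
\tfrac12\Delta\ip{\omega,\eta}-\tfrac12\dv(\omega\dv\eta+\eta\dv\omega)=\ip{\nabla\omega,\nabla\eta}-\dv\omega\dv\eta+\Ric(\omega,\eta).
\end{equation}

\subsection{The formula}
Write $(d^\nabla S)_{kij}=\nabla_kS_{ij}-\nabla_iS_{kj}$.

\begin{proposition}\label{P:bochner}
Let $F$ be a smooth closed family that is injective at every point. Then
\begin{equation}\label{E:new}
\int|\nabla\Phi|^2+\tfrac12|d^\nabla S|^2+|\dv S|^2\leq\int2|\dv F|^2-\sum_{i<j}(\sigma_i+\sigma_j)^2K_{ij},
\end{equation}
and, pointwise,
\begin{equation}\label{E:AY}
|F^T\nabla F|^2\leq2|F|^2\big(2|\nabla F|^2-|\nabla\Phi|^2\big).
\end{equation}
\end{proposition}

Inequality \eqref{E:AY} refines the infinitesimal form of an inequality of Araki and Yamagami \cite{AY}.

\begin{proof}
Write $F=uS$, where $u:T\Sigma\to\R^d$ is a fibrewise isometric embedding. Then $\Phi=uSu^T$. Set
\[ a_{kij}=\nabla_kS_{ij},\qquad \vartheta_{kij}=\ip{\nabla_ku_i,u_j}=-\vartheta_{kji},\qquad b_{kij}=\sigma_i\vartheta_{kij}, \]
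and $E=\sum\sigma_i\sigma_j\vartheta_{kij}^2=-\sum b_{kij}b_{kji}\geq0$. Then
\[ \nabla_kF_i=\sum_j(a_{kij}+b_{kij})u_j+B_{ki}, \]
where $B_{ki}$ is $\sigma_i$ times the component of $\nabla_ku_i$ normal to the image of $u$. Since $F$ is closed, $B_{ki}$ and $a_{kij}+b_{kij}$ are symmetric in $k,i$. Also $\ip{\nabla_k\Phi\,u_i,u_j}=a_{kij}+b_{kij}+b_{kji}$, and each of the two off-diagonal blocks of $\nabla\Phi$ is given by $B$. Hence
\begin{align}
|\nabla F|^2&=|B|^2+|a|^2+2\ip{a,b}+|b|^2,\label{E:dF}\\
|\nabla\Phi|^2&=2|B|^2+|a|^2+4\ip{a,b}+2|b|^2-2E.\label{E:dPhi}
\end{align}
So $2|\nabla F|^2-|\nabla\Phi|^2=|a|^2+2E$. As $\ip{\nabla_kF_i,F_j}=\sigma_ja_{kij}+\sigma_i\sigma_j\vartheta_{kij}$, this gives \eqref{E:AY}.

Consider the vector field $J_k=\sum S_{ki}S_{lj}\vartheta_{lij}$. By the skew-symmetry of $\vartheta$ and the Ricci identity for $u$,
\begin{align*}
2\dv J={}&\sum_{i\neq j}\sigma_i\sigma_jK_{ij}+\sum\sigma_i\sigma_j\big(\ip{\nabla_ju_i,\nabla_iu_j}-\ip{\nabla_iu_i,\nabla_ju_j}\big)\\
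&+2\sum\nabla_k(S_{ki}S_{lj})\vartheta_{lij}.
\end{align*}
Put $y_j=\sum_kb_{kkj}$ and $\beta=\sum b_{kij}b_{ikj}$. The second sum equals
\[ |B|^2-\Big|\sum_kB_{kk}\Big|^2+\beta-|y|^2. \]
Using $a_{ilj}=a_{lij}+b_{lij}-b_{ilj}$, the last term equals
\[ -2\ip{\dv S,y}+2\sum a_{ilj}b_{lij}=-2\ip{\dv S,y}+2\ip{a,b}+2|b|^2-2\beta. \]
Moreover $|\dv F|^2=|\dv S+y|^2+|\sum_kB_{kk}|^2$ and $|b|^2-\beta=\frac12|d^\nabla S|^2$. Therefore
\[ 2\dv J=\sum_{i\neq j}\sigma_i\sigma_jK_{ij}+|B|^2+2\ip{a,b}+|b|^2+\tfrac12|d^\nabla S|^2+|\dv S|^2-|\dv F|^2 . \]
Integrate, and add the identity $0=\int|\nabla F|^2-|\dv F|^2+\sum_{i\neq j}\sigma_i^2K_{ij}$, which follows from \eqref{E:bochner}. By \eqref{E:dF} and \eqref{E:dPhi}, the terms in $B,a,b$ add up to $|\nabla\Phi|^2+2E$. Dropping $E$ gives \eqref{E:new}.
\end{proof}

\subsection{The curvature term}
For $S\geq0$ and $A$ symmetric and traceless, define
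\[ \cK(S,A)=\sum_{i<j}(\sigma_i+\sigma_j)^2(A_{ij}^2-A_{ii}A_{jj})=\tr(S^2A^2)+\tr(SASA)-(\tr SA)^2 . \]

\begin{lemma}\label{L:algebra}
One has $\cK(S,A)\leq|S|^2|A|^2$. If equality holds and $|S|=|A|=1$, then $S^2=A^2=P/2$, where $P$ is the orthogonal projection onto a $2$-plane.
\end{lemma}
\begin{proof}
Put $x_i=\sigma_iA_{ii}$. Since $\tr A=0$,
\[ \cK=\sum_{i\neq j}\tfrac12(\sigma_i+\sigma_j)^2A_{ij}^2+\Big(\sum_ix_i^2-\sum_{i\neq j}x_ix_j\Big). \]
We have $\frac12(\sigma_i+\sigma_j)^2\leq|S|^2$, and the bracket is at most $(\sum|x_i|)^2\leq|S|^2\sum A_{ii}^2$. This proves the inequality.

Suppose equality holds. If $A_{ij}\neq0$ for some $i\neq j$, then $\sigma_i=\sigma_j$ and the other eigenvalues of $S$ vanish. If the diagonal of $A$ is non-zero, then $|A_{ii}|$ is proportional to $\sigma_i$, and $x_ix_j\leq0$ for $i\neq j$. So at most two $\sigma_i$ are non-zero, and $\tr A=0$ forces exactly two equal ones. In both cases $S^2=P/2$ and $A=PAP$. A traceless symmetric $2\times2$ matrix of norm one has square one half of the identity.
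\end{proof}

\section{Index bounds}\label{S:index}

\begin{theorem}\label{T:main}
There are $\delta,C>0$, depending only on $n$, with the following property. Let $\Sigma^n$ be closed and connected, $A$ a smooth traceless symmetric $2$-tensor, and $\rho\geq0$ a smooth function, with $V=|A|^2+\rho\not\equiv0$. Suppose that, for every point and every symmetric $S\geq0$,
\begin{equation}\label{E:H}
-\sum_{i<j}(\sigma_i+\sigma_j)^2K_{ij}\leq\cK(S,A)+\theta\rho|S|^2 .
\end{equation}
Then $b_1(\Sigma)\leq Ck$, where $k$ is the number of negative eigenvalues of $-\Delta-(1-\delta)V$.
\end{theorem}

In this section we assume the hypotheses of the theorem, with an arbitrary $\delta\in(0,1/2]$. Note that $k\geq1$. Taking $S$ of rank one in \eqref{E:H} gives
\begin{equation}\label{E:Ric}
\Ric\geq-(A^2+\theta\rho)\geq-V .
\end{equation}
So, for a closed family $F$ and a function $\zeta$, the integrated Bochner formula for $\zeta F$ gives
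\begin{equation}\label{E:cacc}
\int|\nabla(\zeta F)|^2\lesssim\int|\nabla\zeta|^2|F|^2+\zeta^2\big(V|F|^2+|\dv F|^2\big).
\end{equation}
Here and below, $\lesssim$ hides constants that depend only on $n$.

Let $Q(\varphi)=\int|\nabla\varphi|^2-V\varphi^2$. Let $\psi_1,\ldots,\psi_k$ be $V$-orthonormal solutions of $-\Delta\psi=\mu V\psi$ with $\mu<1-\delta$. By the spectral theorem,
\begin{equation}\label{E:Qplus}
Q_+(\varphi):=Q(\varphi)+\delta\int V\varphi^2+\sum_{l=1}^k\Big(\int V\psi_l\varphi\Big)^2\geq0 .
\end{equation}
We apply $Q$ and $Q_+$ to vector-valued functions by summing over components.

Given a weight $W\geq0$, we say that a family $F$ has \emph{$W$-Gram bound} $\gamma$ if $\int W|a^TF|^2\leq\gamma|a|^2$ for all $a\in\R^d$. Put
\[ D(F)=V|S|^2-\theta\rho|S|^2-\cK(S,A). \]
By Lemma \ref{L:algebra}, $D(F)\geq0$.

\begin{lemma}\label{L:basic}
Let $F$ be a closed family of class $H^1$ with $V$-Gram bound $\gamma$. Then
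\begin{equation}\label{E:basic}
\int|\nabla\sigma(F)|^2+D(F)\lesssim\int|\dv F|^2+\delta\int V|F|^2+k\gamma .
\end{equation}
If $F$ is smooth and injective, then also
\begin{equation}\label{E:lower}
\int|\nabla\Phi|^2\geq(1-\delta)\int V|F|^2-nk\gamma .
\end{equation}
\end{lemma}
\begin{proof}
Assume first that $F$ is smooth and injective. Since $\Phi$ has rank $n$, every constant matrix $T$ satisfies $\ip{\Phi,T}^2\leq n|T\Phi|^2=n|TF|^2$. So $\int V\ip{\Phi,T}^2\leq n\gamma|T|^2$, and by duality $|\int V\psi_l\Phi|^2\leq n\gamma$. Now \eqref{E:lower} follows from \eqref{E:Qplus}.

By \eqref{E:H}, the right-hand side of \eqref{E:new} is at most $\int2|\dv F|^2+V|F|^2-D(F)$. Also, $\nabla\tr S$ is the sum of $\dv S$ and a trace of $d^\nabla S$. Together with \eqref{E:lower}, this gives \eqref{E:basic}.

In general, approximate $F$ in $H^1$ by smooth closed families, and append to them a small multiple of $d\iota$, where $\iota$ is a smooth embedding of $\Sigma$ in a Euclidean space. The left-hand side of \eqref{E:basic} is lower semicontinuous under this approximation.
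\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

Suppose the theorem is false. Then there is a sequence of data $(\Sigma,A,\rho,\delta)$ satisfying its hypotheses, with $\delta\to0$ and $k/b_1(\Sigma)\to0$. We omit the index of the sequence from the notation. From now on, the constants hidden in $\lesssim$ are required only to be independent of that index, and $o(\cdot)$ refers to the limit along the sequence. Put
\[ \varepsilon=\big(\delta+k/b_1(\Sigma)\big)^{1/2}\to0 . \]

\subsection{Almost harmonic forms}
A harmonic form with $V|\omega|^2\equiv0$ is parallel by \eqref{E:Ric}, and hence zero. So $\int(\dv\omega)^2+V|\omega|^2$ defines a norm equivalent to the $H^1$ norm on closed forms. Consider the eigenvalue problem
\[ \int\dv\omega\,\dv\eta=\lambda\int V\ip{\omega,\eta}\quad\text{for all closed }\eta, \]
for closed $\omega$. Let $\cL$ be the span of the eigenforms with $\lambda\leq\varepsilon$, and $N=\dim\cL<\infty$. These forms are smooth by elliptic regularity, and they include the harmonic forms. Thus
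\begin{equation}\label{E:small}
\delta\leq\varepsilon^2,\qquad k\leq\varepsilon^2N .
\end{equation}

Let $\cE$ be the orthogonal complement of $\cL$ among closed $H^1$ forms. Then $\dv$ maps $\cE$ isomorphically onto the orthogonal complement of $\R+\dv\cL$ in $L^2$. Let $\cT:L^2\to\cE$ be its inverse, extended by zero. By construction,
\begin{equation}\label{E:T}
\int V|\cT v|^2\leq\varepsilon^{-1}\int v^2 .
\end{equation}
The operator $\cT$ differs from $d\Delta^{-1}$ by a smoothing operator of finite rank. So $\cT$ and its adjoint map $L^p$ to $W^{1,p}$ for $2\leq p<\infty$.

From now on, $F$ denotes the $\R^d$-valued family obtained by appending a very small multiple of $d\iota$ to a $V$-orthonormal basis of $\cL$. It is smooth, closed and injective, has $V$-Gram bound $2$, and satisfies
\[ N\leq\int V|F|^2\leq N+1,\qquad\int|\dv F|^2\lesssim\varepsilon N . \]
Set
\[ m=|F|>0,\qquad U=FF^T/m,\qquad p_j=\sigma_j^2/m^2,\qquad p=\max_jp_j . \]
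The function $U$ has values in $\Sym^2\R^d$, and $m^2/n\leq|U|^2\leq m^2$.

\begin{definition}
A sequence of sections $Y$ of Euclidean vector bundles with metric connections is \emph{tame} if $|Y|\lesssim1$ and $\int m^2|\nabla Y|^2\lesssim N$.
\end{definition}

The ranks of the bundles may be unbounded; ours are built from $T\Sigma$ and trivial bundles. The tensor product of two tame sections is tame, and so is any contraction of one with the other.

\begin{lemma}\label{L:equality}
The integrals
\[ \int m\big|(A^2+\theta\rho-\tfrac12V)S\big|,\qquad\int Vm^2\big|p-\tfrac12\big|,\qquad\int V\big||U|^2-\tfrac12m^2\big| \]
and the integrals $\int m^{-2}|F^T\nabla F|^2$ and $\int|\nabla m|^2$ are all $o(N)$. The sections $F/m$, $U/m$ and $p$ are tame. For every tame function $\zeta\geq0$,
\begin{equation}\label{E:weighted}
\int\zeta|\nabla F|^2\leq\tfrac12\int\zeta Vm^2+o(N).
\end{equation}
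\end{lemma}
\begin{proof}
By \eqref{E:basic} and \eqref{E:small}, $\int D(F)=o(N)$. The first three integrands, and $D$, are continuous functions of $(S,A,\sqrt\rho)$ that are homogeneous of degree two in $S$ and in $(A,\sqrt\rho)$. Normalize so that $|S|=V=1$. If $D=0$, then $\rho=0$ because $\theta<1$, and the three integrands vanish by Lemma \ref{L:algebra}. By compactness, each is at most $\eta Vm^2+C(\eta,n)D$, for any $\eta>0$. So their integrals are $o(N)$.

Let $M\geq0$ be a field of symmetric $d\times d$ matrices with $|M|_{op}\lesssim1$ and $\int m^2|\nabla M|_{op}^2\lesssim N$. Apply \eqref{E:bochner} to all pairs of components of $F$, pair with $M$, and integrate. The terms containing $\dv F$ are $o(N)$. By \eqref{E:Ric} and the estimate for the first integral,
\begin{equation}\label{E:matrix}
\int\sum_l\ip{M,\nabla_lF\,\nabla_lF^T}\leq-\tfrac12\int\ip{\nabla M,\nabla(FF^T)}+\tfrac12\int V\ip{M,FF^T}+o(N).
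\end{equation}
Taking for $M$ the identity, we get $\int|\nabla F|^2\leq N/2+o(N)$, which gives the tameness statements. On the other hand, $\int|\nabla\Phi|^2\geq N-o(N)$ by \eqref{E:lower}. So \eqref{E:AY} gives $\int m^{-2}|F^T\nabla F|^2=o(N)$, and therefore $\int|\nabla m|^2=o(N)$. Finally, \eqref{E:weighted} is \eqref{E:matrix} for $M$ equal to $\zeta$ times the identity.
\end{proof}

Define a $1$-form with values in $\Sym^2\R^d\otimes\Sym^2\R^d$, and a vector-valued function, by
\[ \xi=U\otimes dU-dU\otimes U,\qquad f=m^{-2}\sum_l\xi(e_l)\otimes F_l . \]
Note that $|f|\lesssim|\nabla F|$. Below, $\ip{\nabla U,Y}$ denotes contraction in one $\Sym^2\R^d$ index only; all other indices, including tangent ones, remain free.

\begin{lemma}\label{L:null}
\begin{enumerate}[a)]
\item If $Y$ is tame with values in $\Sym^2\R^d$, then $Q(U,mY)=o(N)$.
\item If $Y$ is tame with values in $\Sym^2\R^d\otimes\mathcal H$, for any bundle $\mathcal H$, then $\int|\ip{\nabla U,Y}|^2=o(N)$.
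\item $N\lesssim\int|f|^2\lesssim N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e_{lj}=|\nabla_lF_j|^2=e_{jl}$. Differentiating $U$ gives
\begin{equation}\label{E:dU}
|\nabla_lU|^2=2\sum_jp_je_{lj}+O\big(m^{-1}|F^T\nabla F||\nabla F|\big),
\end{equation}
and the error has integral $o(N)$. By Lemma \ref{L:equality}, $\int p|\nabla F|^2\leq N/4+o(N)$ and $\int V|U|^2=N/2+o(N)$. Hence $Q(U)\leq o(N)$. Since $|\ip{U,T}|\leq|TF|$ for constant $T$, we have $|\int V\psi_lU|^2\leq2$. Thus $Q_+(U)=Q(U)+o(N)$. As $Q_+\geq0$, we conclude that
\begin{equation}\label{E:Uenergy}
Q_+(U)=o(N),\qquad\int|\nabla U|^2=N/2+o(N).
\end{equation}

(a) We have $\int|\nabla(mY)|^2+V|mY|^2\lesssim N$. So $Q_+(U,mY)=o(N)$, by the Cauchy--Schwarz inequality for $Q_+$. The difference between $Q_+(U,mY)$ and $Q(U,mY)$ is $O(\delta N+\sqrt{kN})$.

(b) Let $Y'=YF/m$, a tame section of $\R^d\otimes T\Sigma\otimes\mathcal H$. Let $M=Y'Y'^T$, with all indices except the first contracted. Then
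\[ |\ip{\nabla U,Y}|^2\lesssim\sum_l\ip{M,\nabla_lF\,\nabla_lF^T}+|\nabla m|^2 . \]
The matrix $M$ is tame. Since $FF^T=mU$ and $\int|\nabla m|^2=o(N)$, the right-hand side of \eqref{E:matrix} equals $-\frac12Q(U,mM)+o(N)$. This is $o(N)$ by (a).

(c) The upper bound follows from $|f|\lesssim|\nabla F|$. For the lower bound, note that $\min(p_j,p_l)\geq p_j+p_l-p$. So, by \eqref{E:dU} and \eqref{E:Uenergy},
\[ \int\sum\min(p_j,p_l)\,e_{lj}\geq N/2-N/4-o(N). \]
Since $\int\sum e_{lj}\leq N/2+o(N)$, Cauchy--Schwarz gives $\int\sum p_jp_le_{lj}\geq N/8-o(N)$. Finally,
\[ |f|^2=2m^{-2}\sum_lp_l\big(|U|^2|\nabla_lU|^2-\ip{U,\nabla_lU}^2\big), \]
where $|U|^2\geq m^2/n$ and $|\ip{U,\nabla U}|\lesssim|F^T\nabla F|$. By \eqref{E:dU}, $\int|f|^2\geq N/(2n)-o(N)$.
\end{proof}

\subsection{Multipliers}
We would like to solve $\dv X=f$ with $|X|\lesssim m$ on most of $\Sigma$. The bound \eqref{E:T} is too weak for this, and we have no bound on the number of directions in which $\cT$ is large. We therefore multiply $f$ by tame functions built from those very directions. Put $W=|f|^2/m^2$.

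\begin{lemma}\label{L:mult}
There are an integer $I$ and, for $0\leq i<I$, functions $0<w_i\leq1$, subspaces $\cU_i\subset L^2$, and vector-valued functions $\Psi_i$, such that:
\begin{enumerate}[a)]
\item $\Psi=(\Psi_i)_i$ is tame, and $\int|\Psi|^2|f|^2\gtrsim N$;
\item $\int\ip{\Psi_i,a}^2|f|^2\lesssim|a|^2/I$ for every constant vector $a$;
\item $\sum_i\dim\cU_i\lesssim NI$, and $\int w_iW|\cT v|^2\leq\int v^2$ for $v\perp\cU_i$;
\item at each point, $\sum_{i:\,w_i<\eta}|\Psi_i|^2\leq\eta$ for all $\eta>0$.
\end{enumerate}
The $\Psi_i$ belong to $W^{1,q}$ for all $q<\infty$.
\end{lemma}
\begin{proof}
First we trim $F$. The matrix $\Gamma=\int WFF^T$ has trace $\int|f|^2$. Let $\Pi$ be the projection onto its eigenspaces with eigenvalue greater than $L$, so that $\operatorname{rank}\Pi\lesssim N/L$. By \eqref{E:weighted} with $\zeta=|\Pi F|^2/m^2$,
\[ \tr(\Pi\Gamma)\lesssim\int\zeta|\nabla F|^2\leq\operatorname{rank}\Pi+o(N). \]
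Fix a large constant $L$. By Lemma \ref{L:null}(c), the family $F'=(1-\Pi)F$ then satisfies $\int W|F'|^2\gtrsim N$. It has $W$-Gram bound $L$.

For a function $0<w\leq1$, let $\cU(w)$ be the sum of the eigenspaces with eigenvalue greater than $1$ of the compact form $v\mapsto\int wW|\cT v|^2$ on $L^2$. Let $G(w)$ be the family consisting of the forms $\lambda^{-1/2}\cT v$, where $v$ runs through an orthonormal basis of eigenvectors of $\cU(w)$, and $\lambda$ is the eigenvalue of $v$. This family is $wW$-orthonormal. It has $V$-Gram bound $1/\varepsilon$, by \eqref{E:T}, and $\int|\dv G(w)|^2\leq\dim\cU(w)$.

Bootstrapping the equation $v=\lambda^{-1}\cT^*(wW\cT v)$ shows that the forms in $G(w)$ lie in $W^{1,q}$ for all $q$. It also bounds their supremum in terms of the given member of the sequence, independently of $w$. Since $\dim\cU(w)\leq\dim\cU(1)$, we can choose $I$ such that $\sigma(F'\oplus G(w))^2\leq Im^2$ for all $w$. No bound on $I$ will be needed.

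Put $w_0=1$, and define recursively
\[ G_i=F'\oplus G(w_i),\qquad\tau_i=\frac{\sigma(G_i)^2}{m^2},\qquad w_{i+1}=\frac{w_i}{1+\tau_i/I}. \]
Set
\[ \cU_i=\cU(w_i),\qquad r_i=\sqrt{w_{i+1}/I},\qquad\Psi_i=\frac{r_i\,G_iG_i^T}{m\,|G_i|}, \]
with $\Psi_i=0$ where $G_i=0$. Since $\tau_i\leq I$, we have $w_{i+1}\geq w_i/2$, and
\begin{equation}\label{E:tele}
|w_i^s-w_{i+1}^s|\ \text{ is comparable to }\ w_i^s\tau_i/I\qquad\text{for } s=-\tfrac12,\ \tfrac12,\ 1.
\end{equation}
Also $r_i^2\sigma(G_i)^2=m^2(w_i-w_{i+1})$, so that
\[ n^{-2}(w_i-w_{i+1})\leq|\Psi_i|^2\leq w_i-w_{i+1}. \]
This gives (d) and $|\Psi|\leq1$. Since $1/w_I\geq1+|F'|^2/m^2$ and $|F'|\leq m$, it also gives $\int|\Psi|^2|f|^2\gtrsim\int W|F'|^2\gtrsim N$.

The family $G_i$ has $w_iW$-Gram bound $L+1$, and $\ip{\Psi_i,a}^2|f|^2\leq I^{-1}w_iW|aG_i|^2$. This proves (b). Next, $\dim\cU_i\leq\int w_i\tau_i|f|^2$, so (c) follows from \eqref{E:tele} and the definition of $\cU_i$.

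It remains to bound the energy of $\Psi$. The family $G_i$ has $V$-Gram bound $\lesssim1/\varepsilon$. By \eqref{E:basic}, \eqref{E:small} and (c),
\begin{equation}\label{E:G}
\frac1I\sum_i\int|\nabla\sigma(G_i)|^2+|\dv G_i|^2\lesssim\frac1I\sum_i(N+\dim\cU_i)\lesssim N .
\end{equation}
The map $G\mapsto GG^T/|G|$ is homogeneous of degree one, and Lipschitz with an absolute constant. So it suffices to prove $\sum_i\int|\nabla(r_iG_i)|^2\lesssim N$. We have $\sum r_i^2|G_i|^2\leq m^2$. By \eqref{E:cacc} and \eqref{E:G}, we therefore only need to show that $\sum_i\int|\nabla r_i|^2|G_i|^2\lesssim N$.

Let $H=I^{-1}\sum_jw_j^{1/2}|\nabla\sqrt{\tau_j}|^2$. By Cauchy--Schwarz and \eqref{E:tele},
\[ |\nabla\log w_{i+1}|^2\leq4\Big(\frac1I\sum_{j\leq i}\tau_jw_j^{-1/2}\Big)H\lesssim w_{i+1}^{-1/2}H . \]
Hence
\[ \sum_i|\nabla r_i|^2|G_i|^2\lesssim m^2H\sum_i(w_i-w_{i+1})w_{i+1}^{-1/2}\lesssim m^2H . \]
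Finally, $m^2|\nabla\sqrt{\tau_j}|^2\lesssim|\nabla\sigma(G_j)|^2+\tau_j|\nabla m|^2$, and $I^{-1}\sum_jw_j^{1/2}\tau_j\lesssim1$ by \eqref{E:tele}. So $\int m^2H\lesssim N$ by \eqref{E:G}.
\end{proof}

\subsection{Solving the divergence equation}
Put $f_i=\Psi_i\otimes f$. Let $f_i'$ be obtained by projecting each component of $f_i$ onto the orthogonal complement of $\mathcal Z_i=\cU_i+\R+\dv\cL$. Define the closed families
\[ X_i=\cT f_i',\qquad\text{so that}\qquad\dv X_i=f_i' . \]
They belong to $W^{1,q}$ for all $q$. Like $f_i$, they are skew-symmetric in the two $\Sym^2\R^d$ indices coming from $\xi$. We write $\|\cdot\|$ for the $L^2$ norm.

\begin{lemma}\label{L:proj}
One has $\sum_i\|f_i-f_i'\|^2=o(N)$.
\end{lemma}
\begin{proof}
Let $v$ run through an orthonormal basis of $\mathcal Z_i$, and put $T_{iv}=\int v\,\Psi_i\otimes f$. The sum in question is $\sum_{i,v}|T_{iv}|^2$. Let $Y_{iv}=\sqrt I\,\Psi_i^TT_{iv}$ be the contraction of $\sqrt I\,T_{iv}$ with $\Psi_i$. By Bessel's inequality and Lemma \ref{L:mult}(b),
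\[ \sum_v|a^TT_{iv}|^2\leq\int\ip{\Psi_i,a}^2|f|^2\lesssim|a|^2/I . \]
So $Y=(Y_{iv})$ is the image of $\Psi$ under a constant linear map of bounded operator norm, and is tame. Now $f$ is linear in $\nabla U$, with coefficients formed from the tame sections $U/m$ and $F/m$. Thus Lemma \ref{L:null}(b) gives $\int\sum_{i,v}\ip{Y_{iv},f}^2=o(N)$. Therefore
\[ \sum_{i,v}|T_{iv}|^2=\sum_{i,v}\int\frac{v}{\sqrt I}\ip{Y_{iv},f}\leq\Big(\frac1I\sum_i\dim\mathcal Z_i\Big)^{1/2}o(\sqrt N)=o(N).\qedhere \]
\end{proof}

\begin{lemma}\label{L:cutoff}
There are functions $0<\zeta_i\leq1$ such that $(\zeta_iX_i/m)_i$ and $(\zeta_i\Psi_i)_i$ are tame, and
\[ \sum_i\int m^2|\Psi_i|^2|\nabla\zeta_i|^2\lesssim N,\qquad\sum_i\int\zeta_i^2|f_i|^2\gtrsim N . \]
\end{lemma}
\begin{proof}
Let $f^\alpha$ be the components of $f$. Apply the dual form of Lemma \ref{L:mult}(b) to the functions $vf^\alpha/|f|$, and sum over $\alpha$. This gives $|\int vf_i|^2\lesssim\|v\|^2/I$ for all $v\in L^2$. By duality and \eqref{E:T}, $X_i$ has $V$-Gram bound $\lesssim1/(\varepsilon I)$. Also $\int V|X_i|^2\leq\|f_i\|^2/\varepsilon$. So \eqref{E:basic} and \eqref{E:small} give
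\begin{equation}\label{E:X}
\sum_i\int|\nabla\sigma(X_i)|^2\lesssim\sum_i\|f_i\|^2+k/\varepsilon\lesssim N .
\end{equation}

Let $\mu_i=m(|\Psi_i|^2+1/I)^{1/2}$. Then $\sum\mu_i^2\leq2m^2$ and $\sum\int|\nabla\mu_i|^2\lesssim N$. For a constant $\Lambda\geq1$, put
\[ \zeta_i=\frac{\Lambda\mu_i}{\Lambda\mu_i+\sigma(X_i)} . \]
Then $\zeta_i|X_i|\leq\Lambda\mu_i$ and
\[ (\mu_i+|X_i|)|\nabla\zeta_i|\leq\Lambda|\nabla\mu_i|+|\nabla\sigma(X_i)| . \]
Together with \eqref{E:X} and \eqref{E:cacc}, this proves every assertion except the last, for any fixed $\Lambda$.

Where $\zeta_i<1/2$ and $w_i\geq\eta$, we have
\[ |f_i|^2\leq\mu_i^2W\leq n\Lambda^{-2}\eta^{-1}w_iW|X_i|^2 . \]
Hence, by parts (c) and (d) of Lemma \ref{L:mult},
\[ \sum_i\int_{\{\zeta_i<1/2\}}|f_i|^2\leq\eta\|f\|^2+n\Lambda^{-2}\eta^{-1}\sum_i\|f_i\|^2 . \]
By Lemma \ref{L:mult}(a), we can fix $\eta$ and then $\Lambda$, independently of the member of the sequence, so that this is at most $\frac12\sum_i\|f_i\|^2$.
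\end{proof}

By Lemmas \ref{L:proj} and \ref{L:cutoff}, $\sum_i\int\zeta_i^2\ip{f_i,\dv X_i}\gtrsim N$. So the next lemma gives a contradiction, and completes the proof of Theorem \ref{T:main}.

\begin{lemma}\label{L:divcurl}
One has $\sum_i\int\zeta_i^2\ip{f_i,\dv X_i}=o(N)$.
\end{lemma}
\begin{proof}
Consider the tame sections and the families of vector fields
\[ \hat X_i=\zeta_iX_i/m,\qquad\hat Y_i=\zeta_i\Psi_i\otimes F/m,\qquad Y_i=\zeta_i\hat Y_i/m . \]
By Lemma \ref{L:cutoff}, $|\nabla Y_i|\leq\zeta_im^{-2}R_i$, where $R=(R_i)$ satisfies $\|R\|^2\lesssim N$. Let $\alpha,\beta$ denote the two $\Sym^2\R^d$ indices of $\xi$, and let $\gamma$ denote the remaining indices of $f_i$, together with $i$. The sum in the statement is
\[ \sum_{\alpha,\beta,\gamma}\int\ip{\xi^{\alpha\beta},Y^\gamma}\dv X^{\alpha\beta\gamma}. \]

For a closed $X$ and any vector field $Y$, one has
\[ Y\dv X=\sum_l\nabla_l(X_lY-Y_lX)+\nabla\ip{X,Y}-\Big(\nabla_XY-X\dv Y+\sum_l\ip{X,\nabla_lY}e_l\Big). \]
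Accordingly, the sum splits into three terms, which we estimate in turn. By Lemma \ref{L:null}(b), $\|\ip{\nabla U,\hat X}\|=o(\sqrt N)$.

In the first term, we integrate by parts. Since $d\xi^{\alpha\beta}=2\,dU^\alpha\wedge dU^\beta$, its absolute value is
\[ \Big|\sum\int d\xi^{\alpha\beta}(X^{\alpha\beta\gamma},Y^\gamma)\Big|\lesssim\int|\nabla U|\,|\ip{\nabla U,\hat X}|\,|\hat Y|=o(N). \]

For the second term, let $Z^{\alpha\beta}=\sum_\gamma\ip{X^{\alpha\beta\gamma},Y^\gamma}=\sum_\gamma\ip{\hat X^{\alpha\beta\gamma},\hat Y^\gamma}$. This is tame and skew-symmetric. Therefore $\sum Z^{\alpha\beta}\ip{\nabla U^\alpha,\nabla U^\beta}=0$ and $\sum Z^{\alpha\beta}U^\alpha U^\beta=0$, and
\[ \sum\int\ip{\xi^{\alpha\beta},\nabla Z^{\alpha\beta}}=2\sum\int U^\alpha\ip{\nabla U^\beta,\nabla Z^{\alpha\beta}}=2Q(U,Z^TU). \]
This is $o(N)$ by Lemma \ref{L:null}(a), because $Z^TU/m$ is tame.

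The third term is bilinear in $\nabla Y$ and the contraction of $\xi$ with $X$ over $\alpha,\beta$. Since $|U|\leq m$, it is bounded by a constant times
\[ \sum_i\int m\,|\ip{\nabla U,X_i}|\,|\nabla Y_i|\leq\int|\ip{\nabla U,\hat X}|\,|R|=o(N).\qedhere \]
\end{proof}

\section{Minimal hypersurfaces}\label{S:hyp}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems \ref{MT:sec} and \ref{MT:robust}]
Since $\sec\geq0$ implies \eqref{E:cond}, it suffices to prove Theorem \ref{MT:robust}. Let $A$ be the shape operator and $\rho=\Ric^M(\nu,\nu)$. The Gauss equation
\[ K_{ij}=\sec^M(e_i\wedge e_j)+A_{ii}A_{jj}-A_{ij}^2 \]
turns \eqref{E:cond} into \eqref{E:H}. If $V=|A|^2+\rho$ vanishes identically, then $\Sigma$ has non-negative Ricci curvature by \eqref{E:Ric}, and so $b_1(\Sigma)\leq n$. Otherwise Theorem \ref{T:main} applies, and $k\leq\Ind(\Sigma)$ because $V\geq0$.
\end{proof}

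\begin{proof}[Proof of Theorem \ref{MT:volume}]
We may assume that $\Sigma$ is connected. Choose $\kappa>0$ with $|\sec^M|\leq\kappa$. Since $\sum_{i<j}(\sigma_i+\sigma_j)^2\leq2(n-1)|S|^2$, condition \eqref{E:H} holds with $\rho=4n\kappa$. Moreover,
\begin{align*}
\int|\nabla\varphi|^2-(1-\delta)V\varphi^2\geq{}&(1-\delta)\int|\nabla\varphi|^2-\big(|A|^2+\Ric^M(\nu,\nu)\big)\varphi^2\\
&+\delta\int|\nabla\varphi|^2-5n\kappa\delta^{-1}\varphi^2 .
\end{align*}
So $k$ is at most $\Ind(\Sigma)$ plus the number of eigenvalues of $-\Delta$ below $5n\kappa/\delta$.

Embed $M$ isometrically in a Euclidean space. There, $\Sigma$ has mean curvature bounded in terms of $M$. The Michael--Simon inequality \cite{MS} gives
\[ \|\varphi\|_2^{2+4/n}\leq C_M\big(\|\nabla\varphi\|_2^2+\|\varphi\|_2^2\big)\|\varphi\|_1^{4/n}. \]
By Nash's argument \cite{Nash}, the heat kernel of $\Sigma$ at time one is then bounded in terms of $M$. Taking its trace shows that the number of eigenvalues in question is at most $C_M\vol(\Sigma)$, after enlarging $C_M$.
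\end{proof}

\subsection{Examples}
The isoparametric examples of \cite{GMR} can have negative sectional curvature, but Theorem \ref{MT:robust} applies to them.

\begin{proposition}\label{P:iso}
Consider an isoparametric family in a sphere with four principal curvatures and multiplicities $m_1\leq m_2$. Then \eqref{E:cond} holds strictly for its minimal hypersurface if $m_1\geq4$, and for its focal manifold of codimension $m_1+1$ if $m_2\geq(m_1+4)/2$.
\end{proposition}
\begin{proof}
Let $M^{n+1}$ be minimal in a unit sphere, with second fundamental form satisfying $|\II(X,\cdot)|^2\leq\lambda$ for all unit $X$. The Gauss equation gives $\Ric\geq n-\lambda$, $\sec\leq1+\lambda$, and $\sum_{i\neq j}\sigma_i\sigma_j\sec(e_i\wedge e_j)\geq-\lambda\sum\sigma_i^2$. So, for $\sum\sigma_i^2=1$, the second expression in \eqref{E:cond} is at least
\[ (1+\theta)(n-\lambda)-1-2\lambda>2n-2-4\lambda . \]
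Thus it suffices that $\lambda\leq(n-1)/2$.

For the hypersurface, $n+1=2(m_1+m_2)$, and the squares of the principal curvatures are less than $2(n+1)/m_1-1$, see \cite[Section 4]{GMR}. For the focal manifold, $n+1=m_1+2m_2$, and the shape operators in unit directions have eigenvalues $0,\pm1$. So one can take $\lambda=m_1+1$. In both cases the hypotheses give $\lambda\leq(n-1)/2$.
\end{proof}

\begin{remark}\label{R:lens}
Theorem \ref{MT:sec} fails for one-sided hypersurfaces, even in constant curvature. In the round lens space $L(2q,1)$, minimize area in the non-zero class of $H_2(L(2q,1);\mathbb Z_2)$. One component of the minimizer is a smooth, embedded, non-orientable surface of index zero. By Bredon and Wood \cite{BW}, it has at least $q$ cross-caps, and so $b_1\geq q-1$.
\end{remark}

\end{document}
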